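\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tp}{^{\top}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\dv}{div}

\title{On the Optimal Regret of Adaptive\\ Linear-Quadratic-Gaussian Control}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A controller with $m$ inputs must regulate an unknown linear Gaussian system
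for $T$ steps, at quadratic cost, while seeing only noisy outputs. We
determine its smallest possible regret to first order. The regret is
$(2m\sqrt{\kappa}+o(1))\sqrt T$, where $\kappa$ is the value of an explicit
convex program that divides a probing budget among frequencies. The lower
bound holds near every system, so logarithmic regret is impossible unless the
uncontrolled output is white noise. Given a stabilizing controller, one policy
attains the bound at all systems outside a set of measure zero. Under state
feedback it does so at every system, and $\kappa$ has a closed form.

The policy adapts the three-stage architecture that Massouli\'e and Xu designed
for information processing systems. It uses no prior distribution, yet it is
asymptotically Bayes optimal for every prior with a continuous density. The
lower bound rests on a van Trees inequality in which the direction of
differentiation is chosen after the data are seen.
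\end{abstract}

\section{Introduction}

Many systems have to be controlled before their dynamics are known. The same
inputs must then both regulate the plant and identify it. This is the dual
control problem of Feldbaum \cite{Fel}. Its standard test case is a linear
system with Gaussian noise and quadratic cost, which comes in two forms:
\begin{enumerate}
\item \emph{State feedback} (LQR): the controller observes the state exactly.
\item \emph{Output feedback} (LQG): the controller observes a noisy linear
function of the state, and must also learn how to filter it.
\end{enumerate}
In both forms, an input that teaches something new is not the best input for
regulation. The resulting loss, measured against a controller that knows the
system, is the {\bf regret}. We ask:
\begin{center}
\emph{What is the exact price of not knowing a linear system?}
\end{center}
Under state feedback the regret over $T$ steps is known to be of order
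$\sqrt T$, but the upper and lower bounds differ by factors that depend on the
system. Under output feedback even the order has been in question. There are
polylogarithmic upper bounds under excitation assumptions and $\sqrt T$ lower
bounds for special systems, and the survey \cite{TZMP} lists matching bounds
as an open problem.

{\bf Preview of main result.} We settle both the order and the constant. For a
known horizon, the local minimax regret at a generic system $\theta$ with $m$
inputs is
\[
\big(2m\sqrt{\kappa(\theta)}+o(1)\big)\sqrt T ,
\]
with $\kappa(\theta)$ given in Definition~\ref{def:fdp}. Under state feedback,
$\kappa=\tr(\Sigma P(\Gamma-\Sigma)P)$. Here $\Sigma$ is the noise covariance,
$P$ solves the Riccati equation, and $\Gamma$ is the state covariance under
optimal control.

Two difficulties arise. First, the best way to probe depends on the system.
Different frequencies reveal different parameters, and white noise can be worse
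than the best probe by an arbitrarily large factor. Second, a controller's own
mistakes also move the input away from the optimum, so they might serve as free
probing. An exact lower bound has to show that no policy gains from this.
Arguments based on expected Fisher information credit those mistakes as
information, and thereby lose a constant factor.

\subsection{Related Research}

Our approach comes from Massouli\'e and Xu \cite{MX}, who ask how many noisy
experts are needed to label a stream of jobs. They treat the information that a
job needs as a vector of work, and price it by a static program that knows the
labels. They then attain that price without knowing the labels. A cheap
Preparation stage gives a coarse estimate, an Adaptive stage buys the mixture of
inspections that suits the estimate, and a wasteful but reliable Residual stage
absorbs the rare failures. In our problem, frequencies take the place of
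experts and the work is a matrix. Designing an experiment for a preliminary
estimate goes back to Chernoff \cite{Che} and to Kiefer and Sacks \cite{KS}.

For state feedback, regret of order $\sqrt T$ up to logarithms is obtained in
\cite{AS,CKM,MTR}. Lower bounds of this order appear in \cite{SF,CCK}.
Simchowitz and Foster \cite{SF} identify the dependence on the dimensions, up
to logarithms and powers of system norms. Wang and Janson \cite{WJ} find the
exact asymptotics of one particular algorithm. Ziemann and Sandberg \cite{ZS}
use the van Trees inequality to improve the dependence of the lower bound on
the system. To our knowledge the optimal constant was not known, even for a
scalar system. A sharp constant is known for minimum variance regulation, where
inputs are free and the regret is logarithmic \cite{Lai}.

For output feedback, regret of order $\sqrt T$ up to logarithms is obtained in
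\cite{SSH}. Lale et al.\ \cite{LAHA} obtain polylogarithmic regret under a
persistence of excitation assumption on the controllers. The lower bound of
\cite{ZS} extends to a special class of partially observed systems. Ours
applies to all of them.

We borrow several tools. That an optimal loop cannot identify its own plant is
classical \cite{LKS,Pol}. The perturbation in Lemma~\ref{lem:blind} is used for
state feedback in \cite{SF,ZS}, and the idea of regressing the input on the
state in a lower bound is from \cite{SF}. Input design in the frequency domain
is surveyed in \cite{Meh}, and Lemma~\ref{lem:dual} is a duality of Elfving's
type \cite{Elf}. Designs tailored to a control task, with no regret charged
during the experiment, are studied in \cite{WSJ}. Probing at the start of the
horizon is advocated in \cite{CHB}. Lemma~\ref{lem:ibp} combines the
integration by parts behind the van Trees inequality \cite{GL} with a
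finite-dimensional form of the Skorokhod isometry \cite{Nua}.

\section{Model and Metrics}

\subsection{The Model}

\emph{System primitives.} A system is a tuple $\theta=(A,B,C,F,\Sigma)$. It has
inputs $u_t\in\R^m$, outputs $y_t\in\R^p$ and states $x_t,s_t\in\R^n$, with
\begin{equation}\label{eq:model}
x_{t+1}=As_t+Bu_t,\qquad y_{t+1}=Cx_{t+1}+e_{t+1},\qquad
s_{t+1}=x_{t+1}+Fe_{t+1}.
\end{equation}
Here $x_0,s_0,y_0$ are zero and the $e_t$ are independent $N(0,\Sigma)$ vectors.
The dimensions are known. Under \emph{output feedback} all five matrices are
unknown. Under \emph{state feedback} it is known that $C=F=I$, so that
$y_{t+1}=Ay_t+Bu_t+e_{t+1}$.

Equation~\eqref{eq:model} is the innovations form of the usual LQG model
\begin{equation}\label{eq:lqg}
\chi_{t+1}=A\chi_t+Bu_t+w_t,\qquad y_t=C\chi_t+z_t,
\end{equation}
whose independent Gaussian noises have covariances $\Sigma_w,\Sigma_z\succ0$.
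Let $\Pi$ be the stabilizing solution of the Kalman equations
\begin{equation}\label{eq:kalman}
\Pi=A\Pi^+A\tp+\Sigma_w,\quad \Sigma=C\Pi C\tp+\Sigma_z,\quad
F=\Pi C\tp\Sigma^{-1},\quad \Pi^+=(I-FC)\Pi .
\end{equation}
If the filter starts in steady state, $\chi_0\sim N(0,\Pi^+)$, then the
predicted state $x_t$ and the filtered state $s_t$ obey \eqref{eq:model}.

\emph{Filters.} Put $\bar A=A(I-FC)$ and $G(z)=C(zI-\bar A)^{-1}$. Any candidate
$\theta$ can be run on the observed data, from $x_0(\theta)=0$:
\begin{equation}\label{eq:filter}
\hat y_t(\theta)=Cx_t(\theta),\quad
s_t(\theta)=x_t(\theta)+F(y_t-\hat y_t(\theta)),\quad
x_{t+1}(\theta)=As_t(\theta)+Bu_t .
\end{equation}
For the true system this recovers $x_t$ and $s_t$. The predictor is
$\hat y_t(\theta)=\sum_{j\ge1}M_j(\theta)(y_{t-j};u_{t-j})$, where
$M_j(\theta)=C\bar A^{j-1}[AF,\ B]$.

\subsection{Conditions on the System}

Fix known cost matrices $Q,R\succ0$. A matrix is stable if its spectral radius
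is less than one. We call $\theta$ {\bf well posed} if $\Sigma\succ0$, $(A,B)$ is
stabilizable and $\bar A$ is stable. Then $(A,C)$ is detectable, and the Riccati
equations
\begin{equation}\label{eq:ric}
P=C\tp QC+K\tp RK+L\tp PL,\qquad RK+B\tp PL=0,\qquad L=A+BK
\end{equation}
have a unique solution with $L$ stable. It is analytic in $(A,B,C)$. The optimal
controller of $\theta$ is $u_t=Ks_t(\theta)$. Define
\[
\Psi=R+B\tp PB,\qquad \Gamma=L\Gamma L\tp+F\Sigma F\tp,\qquad
J=PL\Gamma^{1/2},\qquad S=P-C\tp QC .
\]
The optimal average cost is $\rho(\theta)=\tr((Q+F\tp SF)\Sigma)$.

The lower bound needs nothing more. The upper bound needs the parameters to be
identifiable. Under state feedback, every well-posed system is called
{\bf regular}. Under output feedback, a well-posed system is regular if $A$ is
invertible, $(A,C)$ is observable and $\Gamma\succ0$. Regular systems form an open
subset of full measure among the well-posed ones (Appendix~\ref{app:generic}).

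A class $\Theta$ is {\bf admissible} if it is a compact set of regular systems,
all internally stabilized by one known finite-dimensional linear controller. We
call this the \emph{safe controller}. It can be zero if the plants are stable.
Every regular system has an admissible neighborhood, because its own optimal
controller stabilizes nearby systems.

\subsection{Control Policies and Performance Metrics}

A policy $\psi$ knows the horizon $T$. It chooses $u_t$ from $y_1,\dots,y_t$ and
private randomness. Its regret is
\[
\Reg_T(\psi,\theta)=\E_\theta\sum_{t=0}^{T-1}
\big(y_{t+1}\tp Qy_{t+1}+u_t\tp Ru_t\big)-T\rho(\theta).
\]
A policy can be tailored to a single system, so a lower bound must range over a
neighborhood. Let $\mathcal B_T(\theta_0)$ consist of the systems with the same
$C,F,\Sigma$ as $\theta_0$ and with $|[A,B]-[A_0,B_0]|\le T^{-1/5}$. Throughout,
$|\cdot|$ is the Euclidean or Frobenius norm, $|v|_\Psi^2=v\tp\Psi v$, and
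$\|\cdot\|$ is the $\ell^2$ norm of a signal over time.

\section{Main Result}

\begin{definition}\label{def:fdp}
For a probability measure $\varphi$ on the unit circle, let
$W_\varphi=\operatorname{Re}\int G(z)^*\Sigma^{-1}G(z)\,d\varphi(z)$. The
{\bf Fundamental Design Program} is
\[
\kappa(\theta)=\inf_\varphi\ \tr\big(J\tp W_\varphi^{-1}J\big).
\]
For singular $W_\varphi$ the objective means
$\sup_{X\in\R^{n\times n}}[2\tr(X\tp J)-\tr(X\tp W_\varphi X)]$.
\end{definition}

\begin{theorem}\label{thm:main}
The following hold under both output feedback and state feedback.
\begin{enumerate}
\item[(a)] For every well-posed $\theta_0$ and all policies $\psi_T$,
\[
\liminf_{T\to\infty}\ \sup_{\theta\in\mathcal B_T(\theta_0)}
\frac{\Reg_T(\psi_T,\theta)}{\sqrt T}\ \ge\ 2m\sqrt{\kappa(\theta_0)} .
\]
\item[(b)] For every admissible $\Theta$ there are policies $\psi^*_T$ with
\[
\limsup_{T\to\infty}\ \sup_{\theta\in\Theta}
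\Big(\frac{\Reg_T(\psi^*_T,\theta)}{\sqrt T}-2m\sqrt{\kappa(\theta)}\Big)\le0 .
\]
\item[(c)] Let $\pi$ be a prior supported in an admissible $\Theta$, with $\Sigma$
fixed and with a continuous density in the other unknown matrices. Then
$\int\Reg_T(\psi^*_T,\theta)\,d\pi$ and $\inf_\psi\int\Reg_T(\psi,\theta)\,d\pi$
are both equal to $(2m\int\sqrt\kappa\,d\pi+o(1))\sqrt T$.
\end{enumerate}
\end{theorem}

Since $\kappa$ is continuous on regular systems, (a) and (b) determine the local
minimax regret at each of them. Part (c) gives the cost of the optimal dual
controller to first order, and shows that knowing the prior does not reduce it.

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(i)] Under state feedback, $\kappa=\tr(\Sigma P(\Gamma-\Sigma)P)$.
\item[(ii)] Every well-posed system has $\kappa>0$, unless $CA^jF=0$ for all
$j\ge1$, that is, unless its uncontrolled output is white noise.
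\item[(iii)] Part (a) also holds in the model \eqref{eq:lqg} with known $\Sigma_w$
and $\Sigma_z$, the supremum being over $(A,B,C)$ within $O(T^{-1/5})$ of
$(A_0,B_0,C_0)$.
\end{enumerate}
\end{corollary}

\emph{An example.} For a regular system with $n=m=p=1$, the best $\varphi$ is a
point mass at $z=1$ if $\bar A\ge0$, and at $z=-1$ otherwise. Hence
\[
\sqrt\kappa=\frac{\Sigma P\,|LF|\,(1-|\bar A|)}{|C|\sqrt{1-L^2}} .
\]
White noise corresponds to uniform $\varphi$, which multiplies this value by
$\sqrt{(1+|\bar A|)/(1-|\bar A|)}$.

\section{Proof Overview and Preliminaries}

\subsection{The Main Ideas}

The proof answers three questions. What does a policy pay for? Which
information must it buy? What is the cheapest way to buy it? The three lemmas
below address these in turn, and are proved in Appendix~\ref{app:prelim}.

A policy pays for its \emph{deviation} $v_t=u_t-Ks_t$ from the optimal input.
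Let $V_T=\E_\theta\sum_{t<T}|v_t|_\Psi^2$.

\begin{lemma}\label{lem:regret}
For every policy, $\Reg_T\le V_T$. For every $\eta\in(0,1)$ and every compact set
of well-posed systems, there are $k$ and $c$ such that
$\Reg_T\ge(1-\eta)V_{T-k}-c$ on that set, for all policies and all $T\ge k$.
\end{lemma}

Ordinary regulation identifies most parameters at no cost. The exceptions are
the \emph{blind directions}, which change $[A,B]$ by $\Delta[-K,I]$ for some
$\Delta\in\R^{n\times m}$. A dot denotes a directional derivative with the data
held fixed.

\begin{lemma}\label{lem:blind}
Perturb $[A,B]$ in a direction $H$, with $C$ and $F$ fixed. Then
\[
\dot x_{t+1}=\bar A\dot x_t+H(s_t;u_t),\qquad \dot s_t=(I-FC)\dot x_t,
\]
so the derivative of $\hat y$ is $G$ applied to the signal $H(s_t;u_t)$. If
$H=\Delta[-K,I]$, this signal is $\Delta v_t$, and
$\dot K=-\Psi^{-1}\Delta\tp PL$.
\end{lemma}

A blind direction is thus visible only through deviations, but it does change
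the optimal gain. Suppose that each coordinate of $\Psi^{1/2}v$ carries an
independent probe with energy $\lambda\sqrt T$ and spectrum $\varphi$. Each column
of $\Delta\Psi^{-1/2}$ then receives information $\lambda\sqrt T\,W_\varphi$. An
error $\Delta$ costs $|J\tp\Delta\Psi^{-1/2}|^2$ per step. This suggests a total
cost of
\[
m\sqrt T\,\big(\lambda+\lambda^{-1}\tr(J\tp W_\varphi^{-1}J)\big),
\]
whose infimum is $2m\sqrt{\kappa T}$. The policy uses a near-optimal solution of
this program, and the lower bound uses its dual.

For a real unit vector $a=(a_0,\dots,a_k)$, let $W_a$ be $W_\varphi$ for the
measure with density $|\sum_ja_jz^j|^2$ relative to the uniform one. Write
$\kappa_a=\tr(J\tp W_a^{-1}J)$.

\begin{lemma}\label{lem:dual}
For well-posed $\theta$,
\begin{equation}\label{eq:dual}
\sqrt{\kappa(\theta)}=\sup\Big\{\tr(X\tp J):\ X\in\R^{n\times n},\
\max_{|z|=1}|\Sigma^{-1/2}G(z)X|\le1\Big\}.
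\end{equation}
On regular systems, $\kappa$ is continuous and every $W_a$ is positive definite.
For admissible $\Theta$ and $\eta>0$, there is a finite list of vectors $a$ such
that $\min_a\kappa_a\le\kappa+\eta$ on $\Theta$.
\end{lemma}

\subsection{Additional Notation}

An event is \emph{overwhelming} if its complement has probability $O(T^{-k})$ for
every $k$. We write $Z\prec b_T$, or $Z=O_\prec(b_T)$, if $|Z|\le T^\gamma b_T$ is
overwhelming for every $\gamma>0$. These bounds are uniform in the true system
and in any time index. If $b_T$ is a power of $T$ and $|Z|$ is also bounded by a
polynomial in $T$ and $\|e\|$, then $\E|Z|=O(T^\gamma b_T)$ for every $\gamma>0$.
The letter $c$ denotes positive constants. We use three standard facts.
\begin{enumerate}
\item[(F1)] On a compact set of well-posed systems, the filters \eqref{eq:filter}
and their first two derivatives in $\theta$ have impulse responses that decay at
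a uniform geometric rate. They are therefore bounded on $\ell^2$ and on
$\ell^\infty$. The loop formed by a plant and the optimal controller of a
sufficiently close system is uniformly exponentially stable, since its
eigenvalues are those of $L$ and $\bar A$ when the two systems coincide.
\item[(F2)] Let a uniformly exponentially stable linear system be driven by
independent Gaussian noise for $N\le T$ steps, from an initial state that is
$O_\prec(1)$. Then its signals are $O_\prec(1)$. Their empirical covariances, at
lags $O(\log^2T)$, are within $O_\prec(N^{-1/2})$ of the stationary ones. This
follows from Gaussian tail bounds and the Hanson--Wright inequality.
\item[(F3)] If $f_t$ is determined before $e_t$ is drawn and $\|f\|\prec b_T$, then
$\sum_te_t\tp f_t\prec b_T$. This follows from the Gaussian exponential
martingale.
\end{enumerate}

\subsection{Proof Outline}

Section~\ref{sec:policy} describes the policy. Section~\ref{sec:lower} proves the
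lower bound. Sections~\ref{sec:upper} and~\ref{sec:residual} bound the costs of the
three stages, and Section~\ref{sec:final} assembles the theorem.

\section{Design of the Control Policy}\label{sec:policy}

Fix an admissible $\Theta$, a tolerance $\eta>0$, and the list from
Lemma~\ref{lem:dual}. Set $N_1=\lceil T^{2/5}\rceil$ and $N_2=\lceil T^{3/5}\rceil$.
We may assume that the safe controller has no pole on the unit circle: scaling
its state matrix slightly removes such poles and preserves stability on
$\Theta$.

\subsection{Local Coordinates}

Under output feedback, $\theta$ and $(UAU^{-1},UB,CU^{-1},UF,\Sigma)$ are called
\emph{similar}. They give the same law to the data, and have the same $\hat y$,
$v$, $\Psi$ and $\kappa$. At a regular $\theta$, consider the following spaces of
perturbations of $(A,B,C,F)$:
\[
\cU=\{(-\Delta K,\Delta,0,0):\Delta\in\R^{n\times m}\},\qquad
\cS=\{(XA-AX,XB,-CX,XF):X\in\R^{n\times n}\}.
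\]
These are the blind directions and the infinitesimal similarities. Let $\cN$ be
the orthogonal complement of $\cU+\cS$. Under state feedback, only $(A,B)$ is
perturbed, $\cS=\{0\}$, and similar means equal.

Let $\cI(h)=\E|D\hat y_t(\theta)[h]|^2_{\Sigma^{-1}}$, computed in the stationary
loop of $\theta$ with its own optimal controller. The next lemma is proved in
Appendix~\ref{app:coord}.

\begin{lemma}\label{lem:coord}
There are $c,\beta_0>0$ such that the following hold for all
$\theta_1\in\Theta$, with $\cU,\cN,\cI$ taken at $\theta_1$.
\begin{enumerate}
\item[(i)] Let $\theta\in\Theta$, and suppose that $(M_1,\dots,M_{2n},\Sigma)$
differs by at most $\beta\le\beta_0$ between $\theta$ and $\theta_1$. Then $\theta$
is similar to a system $\theta'$ with $|\theta'-\theta_1|\le c\beta$, such that the
$(A,B,C,F)$ part of $\theta'-\theta_1$ lies in $\cU\oplus\cN$.
\item[(ii)] $\cI(\nu)\ge|\nu|^2/c$ for all $\nu\in\cN$.
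\end{enumerate}
\end{lemma}

\subsection{Multi-stage Control Policy}

\paragraph{Preparation stage.} For $N_1$ steps, apply the safe controller and
add independent $N(0,I)$ noise to its output. Regress $y_t$ on the previous
$\ell=\lceil\log^2T\rceil$ outputs and inputs by least squares. This estimates
$M_1,\dots,M_{2n}$, and the covariance of the residuals estimates $\Sigma$. Let
$\theta_1$ be a system in $\Theta$ for which $(M_1,\dots,M_{2n},\Sigma)$ is closest to
these estimates. A subscript $1$ on $K,\Psi,J,G,\Sigma$ refers to $\theta_1$.

\paragraph{Adaptive stage.} \emph{Workload.} Choose $a$ from the list to minimize
$\kappa_a(\theta_1)$, and set
\[
\lambda=\sqrt{\kappa_a(\theta_1)+\eta},\qquad \alpha^2=\lambda\sqrt T/N_2 .
\]
Thus $\lambda$ is bounded above and below, and $\alpha$ is of order $T^{-1/20}$.

\emph{Probing.} Draw fresh independent $N(0,I_m)$ vectors $\omega_t$. For $N_2$
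steps, apply
\[
u_t=K_1s_t(\theta_1)+d_t,\qquad d_t=\alpha\Psi_1^{-1/2}\sum_ja_j\omega_{t-j}.
\]
Filters are always run on the whole history.

\emph{Commitment.} Let $\hat h\in\cU\oplus\cN$ minimize
\begin{equation}\label{eq:ls}
\sum_t\big|y_t-\hat y_t(\theta_1)-D\hat y_t(\theta_1)[h]\big|^2_{\Sigma_1^{-1}},
\end{equation}
where the sum is over the $N_2$ outputs of the probing period. Put
$\theta_2=\theta_1+\hat h$. Apply $u_t=K(\theta_2)s_t(\theta_2)$ until the horizon.

\paragraph{Residual stage.} The policy enters this stage if $\theta_2$ is not well
posed, or as soon as an output or a proposed input has norm greater than $T$. It
then discards the proposed input, restarts the safe controller from the zero
state, and uses that controller until the horizon.

\section{Lower Bound on Optimal Regret}\label{sec:lower}

Fix a well-posed $\theta_0$, whose matrices carry the subscript $0$. In this
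section $C,F,\Sigma$ are fixed and only $\vartheta=[A,B]$ varies. For $\epsilon$ of
order $T^{-1/5}$, let $\pi_\epsilon$ be the density proportional to
$(1-|\vartheta-\vartheta_0|^2/\epsilon^2)_+^4$. The symbol $\E$ averages over both
$\vartheta\sim\pi_\epsilon$ and the data.

\begin{proposition}\label{prop:lower}
For every sequence of policies,
$\liminf_T T^{-1/2}\int V_T\,d\pi_\epsilon\ge2m\sqrt{\kappa(\theta_0)}$.
\end{proposition}

We will split the deviation into a constant error $g$ in the gain and a remainder
$r$. The policy pays for both. We then tilt the blind directions by $g$, so that
only $r$ carries information about them. Since $g$ depends on all the data, we
integrate by parts under the posterior, using the following identities.

\begin{lemma}\label{lem:ibp}
Let $q$ be a probability density equal to $\pi_\epsilon$ times a smooth positive
function. Let $f$ be a smooth function and $\xi$ a smooth vector field on the
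closed ball, and put $\delta(\xi)=\dv\xi+\langle\xi,\nabla\log q\rangle$. Then
\[
\int Df[\xi]\,q=-\int f\,\delta(\xi)\,q,\qquad
\int\delta(\xi)^2q=\int\big(-D^2\log q[\xi,\xi]+\tr((D\xi)^2)\big)\,q .
\]
\end{lemma}

\begin{proof}
The first identity is integration by parts. It also applies to
$f=\delta(\xi)$, because $q$ vanishes to fourth order at the boundary. This gives
\[
\int\delta(\xi)^2q=-\int\big(\langle\xi,\nabla\dv\xi\rangle
+\langle(D\xi)\xi,\nabla\log q\rangle+D^2\log q[\xi,\xi]\big)\,q .
\]
Integrate the middle term by parts, and use
$\dv((D\xi)\xi)=\langle\xi,\nabla\dv\xi\rangle+\tr((D\xi)^2)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
We may assume that $\int V_T\,d\pi_\epsilon\le T^{3/5}$. Fix a matrix $X$ that is
feasible in \eqref{eq:dual} at $\theta_0$.

\emph{Step 1: truncating the policy.} Let $d_t=u_t-K_0s_t(\theta_0)$, which the
policy can compute. The plant and the optimal controller of $\theta_0$ form a
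stable loop driven by $e$ and $d$. By (F1), every policy satisfies, on every
sample path,
\begin{equation}\label{eq:gain}
\|(u,y)\|\le c(\|e\|+\|d\|),\qquad \|v-d\|\le c\epsilon(\|e\|+\|d\|).
\end{equation}
Hence $\E\|d\|^2\le c(\E\|v\|^2+\epsilon^2T)\le cT^{3/5}$. Modify the policy as
follows: at the first time when $\sum|d_t|^2$ would exceed $T^{4/5}$, set $d_t=0$,
and keep it zero afterwards. By Markov's inequality, the event $\mathcal E$ that
this happens has probability $O(T^{-1/5})$. After the change $v_t=v_t-d_t$, so by
\eqref{eq:gain} the average of $V_T$ increases by at most
\[
c\epsilon^2\,\E\big[(\|e\|^2+T^{4/5})1_{\mathcal E}\big]
\le c\epsilon^2\big(T\,\mathbb P(\mathcal E)+\sqrt T\big)=O(T^{2/5}).
\]
Here we used that $\|e\|^2$ has mean and variance $O(T)$. We may therefore assume
that $\|d\|\le T^{2/5}$ always. Then $\|v\|\prec T^{2/5}$. All signals below, and
their derivatives in $\vartheta$, are bounded by polynomials in $T$ and $\|e\|$.

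\emph{Step 2: splitting the deviation.} We have $s_{t+1}=Ls_t+Bv_t+Fe_{t+1}$. The
part of $s$ driven by $v$ has norm $O_\prec(T^{2/5})$, and (F2) applies to the part
driven by $e$. Thus
\begin{equation}\label{eq:emp}
\frac1T\sum_{t<T}s_ts_t\tp=\Gamma_0+O_\prec(T^{-1/10}).
\end{equation}
Let $\Lambda$ be the pseudo-inverse of $\Gamma_0^{1/2}$, and define
\[
\bar v_t=\Psi_0^{1/2}v_t,\qquad \sigma_t=\Lambda s_t,\qquad
g=\frac1T\sum_{t<T}\bar v_t\sigma_t\tp,\qquad r_t=\bar v_t-g\sigma_t .
\]
For fixed data, these are smooth functions of $\vartheta$ through
\eqref{eq:filter} and \eqref{eq:ric}. By the Cauchy--Schwarz inequality,
$g\prec T^{-1/10}$ and $\|r\|\prec T^{2/5}$. Expanding the square gives
\[
\|r\|^2=\|\bar v\|^2-2T|g|^2+\sum_t|g\sigma_t|^2 .
\]
By \eqref{eq:emp}, $T^{-1}\sum_t\sigma_t\sigma_t\tp$ is within $O_\prec(T^{-1/10})$ of
an orthogonal projection. Therefore
\begin{equation}\label{eq:pyth}
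\E\|\bar v\|^2\ge\E\|r\|^2+(1-T^{-1/20})\,T\,\E|g|^2-o(1).
\end{equation}

\emph{Step 3: choosing the directions.} Let $X_j$ be the $j$th column of $X$, and
let $\iota_i$ be the $i$th basis vector of $\R^m$. For $i\le m$ and $j\le n$, define
a vector field in $\vartheta$ by
\[
\xi_{ij}=\xi^\circ_{ij}-X_j\iota_i\tp[g\Lambda,\ 0],\qquad
\xi^\circ_{ij}=X_j\iota_i\tp\Psi_0^{1/2}[-K(\vartheta),\ I].
\]
The field $\xi_{ij}^\circ$ does not depend on the data, and
$\xi_{ij}-\xi^\circ_{ij}\prec T^{-1/10}$. The purpose of the correction is the exact
identity
\[
\xi_{ij}\,(s_t;u_t)=X_j\,r_{t,i}.
\]
Write $\partial_{ij}$ for the derivative along $\xi_{ij}$. By Lemma~\ref{lem:blind},
$\partial_{ij}\hat y$ is the filter $GX_j$ applied to the scalar signal
$(r_{t,i})_t$. On the unit circle, $G=G_0+O(\epsilon)$. Parseval's identity and the
constraint on $X$ give
\begin{equation}\label{eq:info}
\sum_{i,j}\|\Sigma^{-1/2}\partial_{ij}\hat y\|^2\le(1+c\epsilon)\|r\|^2 .
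\end{equation}
The same lemma gives $\|\partial_{ij}s\|\prec T^{2/5}$ and
\[
\Psi_0^{1/2}\partial_{ij}K=-\iota_iX_j\tp P_0L_0+O_\prec(T^{-1/10}).
\]
Now differentiate $g$, using
$\partial_{ij}v_t=-(\partial_{ij}K)s_t-K\partial_{ij}s_t$. The terms containing
$\partial_{ij}s$ are $O_\prec(T^{-1/10})$ by the Cauchy--Schwarz inequality. By
\eqref{eq:emp} and $\Gamma_0\Lambda=\Gamma_0^{1/2}$, we obtain
$\partial_{ij}g=\iota_iX_j\tp J_0+O_\prec(T^{-1/10})$. Summing the $(i,j)$ entries,
\begin{equation}\label{eq:slope}
\sum_{i,j}\E\,\partial_{ij}g_{ij}=m\tr(X\tp J_0)+o(1).
\end{equation}

\emph{Step 4: integrating by parts.} The policy does not depend on $\vartheta$, so
the posterior density is
\[
q(\vartheta)\propto\pi_\epsilon(\vartheta)
\exp\Big(-\frac12\sum_{t=1}^T|y_t-\hat y_t(\vartheta)|^2_{\Sigma^{-1}}\Big).
\]
For $\xi=\xi_{ij}$, it follows that
\[
-D^2\log q[\xi,\xi]=\|\Sigma^{-1/2}\partial_{ij}\hat y\|^2-\mathcal M[\xi,\xi]
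-D^2\log\pi_\epsilon[\xi,\xi],\qquad
\mathcal M=\sum_te_t\tp\Sigma^{-1}D^2\hat y_t .
\]
Apply the second identity of Lemma~\ref{lem:ibp} for fixed data, and average over
the data. Three of the resulting terms are $o(\sqrt T)$.
\begin{itemize}
\item Given $\vartheta$, the entries of $\mathcal M$ are martingale sums with mean
zero. So $\E\mathcal M[\xi^\circ_{ij},\xi^\circ_{ij}]=0$. Also
$\mathcal M\prec T^{1/2}$, by (F1) and (F3). Replacing $\xi^\circ_{ij}$ by $\xi_{ij}$
therefore changes the form by $O_\prec(T^{2/5})$.
\item We have $\int|D^2\log\pi_\epsilon|\,d\pi_\epsilon=O(\epsilon^{-2})=O(T^{2/5})$,
and $\xi_{ij}\prec1$ uniformly in $\vartheta$. This bounds the prior term.
\item By (F1), $\|Ds\|\prec T^{1/2}$. Hence $Dg\prec1$ and
$\tr((D\xi_{ij})^2)\prec1$.
\end{itemize}
Together with \eqref{eq:info}, this yields
\[
\sum_{i,j}\E\,\delta(\xi_{ij})^2\le(1+c\epsilon)\E\|r\|^2+o(\sqrt T).
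\]
Finally, apply the first identity of Lemma~\ref{lem:ibp} with $f=g_{ij}$. By
\eqref{eq:slope} and \eqref{eq:pyth},
\begin{align*}
2\sqrt T\big(m\tr(X\tp J_0)+o(1)\big)
&=-2\sqrt T\sum_{i,j}\E\,g_{ij}\delta(\xi_{ij})\\
&\le T\,\E|g|^2+\sum_{i,j}\E\,\delta(\xi_{ij})^2
\le(1+o(1))\,\E\|\bar v\|^2+o(\sqrt T).
\end{align*}
Since $\Psi=\Psi_0+O(\epsilon)$, we have
$\E\|\bar v\|^2=(1+o(1))\int V_T\,d\pi_\epsilon$. Take the supremum over $X$ and use
\eqref{eq:dual}.
\end{proof}

\section{Cost of the Preparation and Adaptive Stages}\label{sec:upper}

In this section we ignore the threshold that triggers the Residual stage. We
will see that it is not reached, with overwhelming probability.

\subsection{Accuracy of the Preparation Stage}

\begin{proposition}\label{prop:prep}
All signals in the Preparation stage are $O_\prec(1)$. With overwhelming
probability, the true system is similar to a system $\theta'$ such that
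$\theta'-\theta_1\prec T^{-1/5}$ and the $(A,B,C,F)$ part $h$ of $\theta'-\theta_1$
lies in $\cU\oplus\cN$.
\end{proposition}

\begin{proof}
The first claim is (F2). In the stationary loop, the injected noise is $u$ minus
the response of the safe controller to $y$, and $e=y-G(AFy+Bu)$. Both transfer
functions are bounded on the unit circle, uniformly on $\Theta$. The spectral
density of $(u,y)$ is therefore bounded below, and so is the stationary
covariance of the regressors, whatever $\ell$ is. By (F2), the same holds for their
empirical covariance, with overwhelming probability.

By (F3), the empirical correlation between the regressors and $e_t$ is
$O_\prec(N_1^{-1/2})$. The omitted lags contribute less than any power of $T$. Hence
the estimates of $M_1,\dots,M_{2n}$ and $\Sigma$ have error $O_\prec(N_1^{-1/2})$.
Since the true system lies in $\Theta$, passing to $\theta_1$ at most doubles this
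error. Now apply Lemma~\ref{lem:coord}(i).
\end{proof}

From here on we describe the true system in the coordinates of $\theta'$.

\subsection{Accuracy of the Adaptive Stage}

\begin{proposition}\label{prop:adapt}
All signals in the probing period are $O_\prec(1)$. There is a random matrix
$\Delta_*\prec1$ such that
\begin{equation}\label{eq:err}
\hat h-h=T^{-1/4}(-\Delta_*K_1,\Delta_*,0,0)+O_\prec(T^{-3/10}).
\end{equation}
On an overwhelming event determined by the Preparation data $\mathcal F_1$,
\begin{equation}\label{eq:risk}
\E\big[\,|J_1\tp\Delta_*\Psi_1^{-1/2}|^2\,\big|\,\mathcal F_1\big]\le m\lambda+o(1).
\end{equation}
\end{proposition}

\begin{proof}
Condition on $\mathcal F_1$. By (F1), the probing loop is uniformly stable and
starts from a state that is $O_\prec(1)$. So (F2) applies to it, and to the
derivatives of the filter. Parametrize $\cU\oplus\cN$ by
\[
h(\Delta,\nu)=T^{-1/4}(-\Delta K_1,\Delta,0,0)+N_2^{-1/2}\nu,\qquad\nu\in\cN .
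\]
We compute the Gram form of \eqref{eq:ls} in these coordinates.

By Lemma~\ref{lem:blind}, the regressor belonging to $\Delta$ is
$T^{-1/4}G_1\Delta d$, apart from a transient of norm $O_\prec(T^{-1/4})$. It does
not depend on the noise $e$ of the probing period. Its scale is
$T^{-1/4}\alpha=(\lambda/N_2)^{1/2}$.

The regressor belonging to $\nu$ is $N_2^{-1/2}$ times a stable filter of $e$ and
$\alpha\omega$. The filter acting on $e$ is within $O_\prec(T^{-1/5})$ of the one that
defines $\cI$ at $\theta_1$.

Since $e$ and $\omega$ are independent, the stationary cross term between the two
regressors is $O(\alpha)$. By (F2), the Gram form is thus
\begin{equation}\label{eq:gram}
\lambda\tr\big(\Psi_1^{-1}\Delta\tp W_a\Delta\big)+\cI(\nu)
+O_\prec(T^{-1/20})\,(|\Delta|^2+|\nu|^2),
\end{equation}
with $W_a$ taken at $\theta_1$. Its leading part is uniformly positive definite, by
Lemmas~\ref{lem:dual} and~\ref{lem:coord}(ii).

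By Taylor's theorem and (F1),
\[
y_t-\hat y_t(\theta_1)=D\hat y_t(\theta_1)[h]+e_t+O_\prec(T^{-2/5}).
\]
Over $N_2$ steps, the remainder has norm $O_\prec(T^{-1/10})$. Let
$(\zeta_\Delta,\zeta_\nu)$ be the inner products of the regressors with
$\Sigma_1^{-1}e$. They are $O_\prec(1)$ by (F3). Let $\mathcal W$ be the operator that
represents the first term of \eqref{eq:gram}, and put
$\Delta_*=\mathcal W^{-1}\zeta_\Delta$. The normal equations show that $\hat h-h$ has
coordinates $\Delta_*+O_\prec(T^{-1/20})$ and $O_\prec(1)$. This is \eqref{eq:err}.

Because $\Sigma_1-\Sigma\prec T^{-1/5}$, the conditional second moment of
$\zeta_\Delta$ is $\mathcal W+o(1)$ on an overwhelming event in $\mathcal F_1$. That of
$\Delta_*$ is then $\mathcal W^{-1}+o(1)$. So each of the $m$ columns of
$\Delta_*\Psi_1^{-1/2}$ has second moment $(\lambda W_a)^{-1}+o(1)$. The left side of
\eqref{eq:risk} is therefore $m\kappa_a(\theta_1)/\lambda+o(1)$, and
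$\kappa_a(\theta_1)\le\lambda^2$.
\end{proof}

\subsection{Total Deviation}

\begin{proposition}\label{prop:cost}
With overwhelming probability $\theta_2$ is well posed. All signals up to the
horizon are $O_\prec(1)$, and
\[
\sum_{t<T}|v_t|_\Psi^2\le
\sqrt T\,\big(m\lambda+|J_1\tp\Delta_*\Psi_1^{-1/2}|^2\big)+O_\prec(T^{9/20}).
\]
\end{proposition}

\begin{proof}
The Preparation stage contributes $O_\prec(T^{2/5})$. During probing, (F1) gives
$v_t=d_t+O_\prec(T^{-1/5})$, and $d_t\prec T^{-1/20}$. By (F2), this period
contributes
\[
m\alpha^2N_2+O_\prec(T^{7/20})=m\lambda\sqrt T+O_\prec(T^{7/20}).
\]

By \eqref{eq:err}, the matrices $(A,B,C,F)$ of $\theta_2$ and $\theta'$ differ by
$O_\prec(T^{-1/4})$. Thus, with overwhelming probability, $\theta_2$ is well posed
and the final loop is uniformly stable. After commitment, all signals are
$O_\prec(1)$ and
\[
v_t=K(\theta_2)s_t(\theta_2)-K(\theta')s_t(\theta')\prec T^{-1/4}.
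\]
We may replace $K_1$ by $K(\theta')$ in \eqref{eq:err}, which makes the leading term a
blind direction at $\theta'$. By Lemma~\ref{lem:blind}, the derivative of $s_t$ along
that term is a stable filter of $T^{-1/4}\Delta_*v$. It is $O_\prec(T^{-1/2})$ once
$\ell$ steps have passed since commitment. For such $t$, Taylor's theorem gives
$s_t(\theta_2)-s_t(\theta')\prec T^{-3/10}$, and the formula for $\dot K$ gives
\[
v_t=-T^{-1/4}\Psi^{-1}\Delta_*\tp PL\,s_t+O_\prec(T^{-3/10}).
\]
By (F2), the empirical covariance of $s_t$ after commitment is
$\Gamma+O_\prec(T^{-1/4})$. This period therefore contributes at most
$\sqrt T\,|J\tp\Delta_*\Psi^{-1/2}|^2+O_\prec(T^{9/20})$. Replacing $J,\Psi$ by
$J_1,\Psi_1$ changes this by $O_\prec(T^{3/10})$.
\end{proof}

\section{Cost of the Residual Stage}\label{sec:residual}

A wrong estimate could destabilize the loop, and an exponentially large cost
could outweigh its small probability. The Residual stage prevents this.

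\begin{proposition}\label{prop:res}
With overwhelming probability the Residual stage is never entered. On every
sample path, $\sum_{t<T}|v_t|^2_\Psi\le cT(T+\|e\|)^2$.
\end{proposition}

\begin{proof}
The policy agrees with the run analyzed in Section~\ref{sec:upper} until it enters
the Residual stage. So the first claim follows from Proposition~\ref{prop:cost}.

For the second claim, use the coordinates of the true system in $\Theta$. Before
the entry time $\tau$, all inputs and outputs have norm at most $T$. By (F1),
$|x_t|\le cT$ for $t\le\tau$. From time $\tau$ on, the loop is uniformly stable and is
driven by $e$ alone. Hence $u_t$ and $s_t=x_t+Fe_t$ have norm at most $c(T+\|e\|)$
at all times.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:final}

\emph{Part (a).} Take $\epsilon=T^{-1/5}$. Apply Lemma~\ref{lem:regret}, then
Proposition~\ref{prop:lower} with horizon $T-k$, and let $\eta\to0$. This gives
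\begin{equation}\label{eq:local}
\liminf_{T\to\infty}T^{-1/2}\int\Reg_T\,d\pi_\epsilon\ge2m\sqrt{\kappa(\theta_0)} .
\end{equation}
Since $\pi_\epsilon$ is supported in $\mathcal B_T(\theta_0)$, part (a) follows.

\emph{Part (b).} By Proposition~\ref{prop:res} and the Cauchy--Schwarz inequality,
the complement of an overwhelming event contributes $o(1)$ to $V_T$. Hence
Lemma~\ref{lem:regret}, Proposition~\ref{prop:cost} and \eqref{eq:risk} give
\[
\Reg_T\le V_T\le(2m\,\E\lambda+o(1))\sqrt T .
\]
We have $\lambda^2\le\kappa(\theta_1)+2\eta$. Also, $\kappa$ is continuous and invariant
under similarity. By Proposition~\ref{prop:prep},
$\E\lambda\le\sqrt{\kappa(\theta)+2\eta}+o(1)$, uniformly on $\Theta$. This holds for each
fixed $\eta$. Letting $\eta$ tend to zero slowly enough with $T$ defines $\psi_T^*$.

\emph{Part (c).} The upper bound follows from (b). For the lower bound, take any
policies. By Lemma~\ref{lem:regret}, $\Reg_T+c\ge0$ on $\Theta$. Write $\pi$ also for
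the prior density, fix $\eta>0$, and let $\mathcal D=\{\pi\ge\eta\}$. Convolve
$\pi1_{\mathcal D}$, in the variables $(A,B)$, with the density $\pi_\epsilon$ centered at
zero. By uniform continuity, the result is at most $(1+\eta)\pi$ for large $T$.
Fatou's lemma and \eqref{eq:local} now give
\[
(1+\eta)\liminf_{T\to\infty}T^{-1/2}\int(\Reg_T+c)\,d\pi
\ge2m\int_{\mathcal D}\sqrt\kappa\,d\pi .
\]
Let $\eta\to0$. \qed

\begin{proof}[Proof of Corollary~\ref{cor}]
(i) If $C=F=I$, then $\bar A=0$ and $W_\varphi=\Sigma^{-1}$ for every $\varphi$. Also
$JJ\tp=PL\Gamma L\tp P=P(\Gamma-\Sigma)P$.

(ii) By \eqref{eq:dual}, $\kappa=0$ forces $J=0$. Then $K\Gamma^{1/2}=0$ by
\eqref{eq:ric}, and $CL\Gamma^{1/2}=0$ because $P\succeq C\tp QC$. The range of
$\Gamma$ contains that of $F$ and is invariant under $L$, which equals $A$ on it.
Hence $CA^jF=CL^jF=0$ for $j\ge1$.

(iii) Let $\Pi,\Pi^+$ belong to $(A_0,B_0,C_0)$. For $A$ near $A_0$, the matrix
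$\tilde\Sigma_w=\Pi-A\Pi^+A\tp$ is positive definite. By \eqref{eq:kalman}, the model
\eqref{eq:lqg} with parameters $(A,B,C_0,\tilde\Sigma_w,\Sigma_z)$ has the same
$\Pi$, $F$ and $\Sigma$. The change of coordinates
$U=\Sigma_w^{1/2}\tilde\Sigma_w^{-1/2}=I+O(|A-A_0|)$ restores the covariance
$\Sigma_w$. So every system in $\mathcal B_T(\theta_0)$ has the input--output law of a
model \eqref{eq:lqg} with the given covariances and with $(A,B,C)$ in the stated
neighborhood.
\end{proof}

\section{Concluding Remarks}

To first order, the dual control problem for linear Gaussian systems reduces to
a static design problem. Half of the optimal regret is spent on one early
experiment, and half on the error that remains after it. Continued adaptation
cannot improve the leading term.

Several cases remain open. The upper bound assumes a known horizon, a known
order and a stabilizing controller, and we have not found the best constant
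for policies that must perform well at all horizons. Under output feedback, we
have not shown that the lower bound is attained at the systems of measure zero
that are not regular. Finally, if $(A,B)$ is known to lie in a smaller family,
the tilted directions of Section~\ref{sec:lower} may leave that family, and the
answer can be different.

\appendix
\section{Proofs}

\subsection{Proofs of Lemmas~\ref{lem:regret}--\ref{lem:dual}}\label{app:prelim}

\begin{proof}[Proof of Lemma~\ref{lem:regret}]
If some input has infinite second moment, then $\Reg_T=V_T=\infty$. Otherwise,
\eqref{eq:ric} gives
$x_{t+1}\tp Px_{t+1}+u_t\tp Ru_t=s_t\tp Ss_t+|v_t|^2_\Psi$, and \eqref{eq:model} gives
\[
\E\big[y_{t+1}\tp Qy_{t+1}+s_{t+1}\tp Ss_{t+1}\big]=\E\,x_{t+1}\tp Px_{t+1}+\rho .
\]
Summing over $t$ yields $\Reg_T=V_T-\E\,s_T\tp Ss_T\le V_T$.

Let $s\tp S_ks$ be the optimal $k$-step cost of the noiseless system started at
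$s$. By Jensen's inequality, the last $k$ steps of any policy cost at least
$\E\,s_{T-k}\tp S_ks_{T-k}$. Hence
\[
\Reg_T\ge V_{T-k}-\E\,s_{T-k}\tp(S-S_k)s_{T-k}-k\rho .
\]
From $s_{t+1}=Ls_t+Bv_t+Fe_{t+1}$ we get $\E|s_{T-k}|^2\le c(1+V_{T-k})$, with $c$
independent of $k$. Under stabilizability and detectability, the Riccati iterates
$S_k$ increase to $S$. The convergence is uniform on compact sets by Dini's
theorem. Take $k$ large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:blind}]
The recursions follow by differentiating \eqref{eq:filter}. In a blind direction,
$\dot A+\dot BK=0$, so $\dot L=B\dot K$. Differentiate the first equation in
\eqref{eq:ric}. The terms in $\dot K$ cancel by the second equation, which leaves
$\dot P=L\tp\dot PL$. Since $L$ is stable, $\dot P=0$. Differentiating the second
equation now gives $\Psi\dot K+\Delta\tp PL=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dual}]
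Put $\|X\|_\theta=\max_{|z|=1}|\Sigma^{-1/2}G(z)X|$. The function
$2\tr(X\tp J)-\int|\Sigma^{-1/2}GX|^2d\varphi$ is concave in $X$, and is affine and
weakly continuous in $\varphi$. Probability measures on the circle form a compact
convex set. Sion's minimax theorem therefore gives
$\kappa=\sup_X[2\tr(X\tp J)-\|X\|_\theta^2]$. Optimizing the scale of $X$ proves
\eqref{eq:dual}.

At a regular system, $(\bar A,C)$ is observable. So for $X\ne0$, the rational
function $GX$ has only finitely many zeros. It follows that $W_a\succ0$, and that
$\|\cdot\|_\theta$ is a norm that depends continuously on $\theta$. Thus $\kappa_a$ and
$\kappa$ are continuous.

Take any $\varphi$. Averaging it with its reflection does not change $W_\varphi$.
Mixing in a fraction $\gamma$ of the uniform measure makes $W_\varphi$ positive
definite, and multiplies the objective by at most $(1-\gamma)^{-1}$. The Fej\'er
means of the resulting measure converge weakly to it. They are even, nonnegative
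trigonometric polynomials with mean one. By the Fej\'er--Riesz theorem they have
the form $|\sum_ja_jz^j|^2$, with $a$ a real unit vector. Hence
$\inf_a\kappa_a=\kappa$. The open sets $\{\kappa_a<\kappa+\eta\}$ cover $\Theta$, and a
finite subcover gives the list.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:coord}}\label{app:coord}

Under state feedback, $M_1=[A,B]$, which gives (i). The derivative of
$\hat y_{t+1}$ in the optimal loop is $(\dot A+\dot BK)s_t$, and
$\Gamma\succeq\Sigma$, which gives (ii). Now consider output feedback.

(i) The first step is the usual perturbation argument for the Ho--Kalman
realization; see \cite{OO}. Since $\Gamma\succ0$, the pair $(L,F)$ is controllable,
and hence so is $(A,[F,B])$. Since $A$ is invertible, $(A,[AF,B])$ is controllable,
and hence so is $(\bar A,[AF,B])$. Let $\cC$ be the controllability matrix of this
last pair, and let $\cO$ be the observability matrix of $(\bar A,C)$. Both have rank
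$n$, uniformly on $\Theta$. The blocks of $\cO\cC$ and $\cO\bar A\cC$ are among
$M_1,\dots,M_{2n}$.

Use the subscript $1$ for $\theta_1$ and $\dagger$ for the pseudo-inverse. With
$U=\cO_1^\dagger\cO$ and $Y=\cC\cC_1^\dagger$, we have
\[
UY=I+O(\beta),\quad U\cC=\cC_1+O(\beta),\quad \cO Y=\cO_1+O(\beta),\quad
U\bar AY=\bar A_1+O(\beta).
\]
After the similarity $U$, the matrices $\bar A,AF,B,C$ thus agree with those of
$\theta_1$ up to $O(\beta)$. So do $A=\bar A+(AF)C$ and $F=A^{-1}(AF)$.

Next, suppose that the element of $\cS$ generated by $X$ lies in $\cU$. Then $CX=0$
and $AX=XL$. Hence $CA^jX=CXL^j=0$ for all $j$, and $X=0$ by observability. So
$\cU+\cS$ is a direct sum of constant dimension, and $\cN$ depends continuously on
$\theta_1$. Consider the map that sends $(X,h)$, with $h\in\cU\oplus\cN$, to the image of
$\theta_1+h$ under the similarity $I+X$. Its derivative at the origin is invertible.
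The inverse function theorem, with constants made uniform by compactness,
completes the proof of (i).

(ii) By continuity and compactness, it suffices to show that $\cI(h)=0$ implies
$h\in\cU+\cS$. Let $h=(\dot A,\dot B,\dot C,\dot F)$ and $E=\dot A+\dot BK$. If the
derivative of $\hat y_t$ vanishes almost surely, then \eqref{eq:filter} gives
\[
\dot x_{t+1}=A\dot s_t+Es_t,\qquad \dot s_t=\dot x_t+\dot Fe_t,\qquad
C\dot x_t=-\dot Cx_t .
\]
Take the conditional expectation of the last equation at time $t+j$, given the
data up to time $t$. This shows that $CA^j\dot s_t$ is a fixed linear function of
$s_t$, for every $j\ge1$. Since $A$ is invertible and $(A,C)$ is observable,
$\dot s_t=Xs_t$ for some matrix $X$.

It follows that $\dot x_t-Xx_t=(XF-\dot F)e_t$. The two sides are independent, so
$\dot F=XF$ and $\dot x_t=Xx_t$. As $\Gamma\succ0$, the first equation gives $E=XL-AX$.
By \eqref{eq:ric}, $A=(I+BR^{-1}B\tp P)L$, so $L$ is invertible. Thus $x_t$ has
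covariance $L\Gamma L\tp\succ0$, and the third equation gives $\dot C=-CX$.
Subtracting from $h$ the element of $\cS$ generated by $X$ leaves an element of
$\cU$. \qed

\subsection{Regular Systems Are Generic}\label{app:generic}

The conditions for regularity are open. Invertibility and observability fail
only on null sets. The set of stabilizable and detectable triples $(A,B,C)$ is open
and connected, since scaling $A$ down to zero stays within it. On this set, the
discriminant of the characteristic polynomial of $L$ is analytic. It is nonzero
when $B=0$ and $A$ is stable with distinct eigenvalues. So $L$ has distinct
eigenvalues for almost every $(A,B,C)$. As $L$ does not depend on $F$, the pair
$(L,F)$ is then controllable for almost every $F$. This is equivalent to
$\Gamma\succ0$. \qed

\end{document}
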